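\documentclass{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsmath}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=red]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\zz}{\mathbb Z}
\newcommand{\qq}{\mathbb Q}
\newcommand{\rr}{\mathbb R}
\newcommand{\kk}{\mathbb K}
\newcommand{\hh}{\mathbb H}
\newcommand{\cat}[1]{\operatorname{CAT}(#1)}
\newcommand{\isom}{\operatorname{Isom}}
\newcommand{\Lim}{\operatorname{Lim}}
\newcommand{\inter}{\operatorname{int}}
\newcommand{\hyp}{\mathcal H}
\newcommand{\mirrors}{\mathcal M}
\newcommand{\sheets}{\mathcal V}
\newcommand{\oo}{\mathrm O^+}

\begin{document}
\title{Real hyperbolization of cubulated groups}
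\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{20F67, 20F65, 22E40, 30F40}
\keywords{Convex cocompact groups; CAT(0) cube complexes; CAT($-1$) groups; closed hyperbolic manifolds; special groups; strict hyperbolization.}

\begin{abstract}
We prove that every Gromov hyperbolic group acting geometrically on a $\cat 0$ cubical complex is isomorphic to a convex cocompact group of isometries of a finite-dimensional real hyperbolic space. In particular, all these groups are $\cat{-1}$. The representation comes from reflections, whose Gram matrix is built out of trees in the crossing graph of the hyperplanes. We then show that every such group is a retract of a uniform real hyperbolic lattice. As a result, all closed aspherical manifolds with cubulated hyperbolic fundamental group are homotopy retracts of closed manifolds of constant curvature $-1$.
\end{abstract}

\maketitle
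\tableofcontents

\section{Introduction}\label{sec:intro}

Convex cocompact groups of isometries of the real hyperbolic space $\hh^N$ are the examples on which Gromov's theory of hyperbolic groups \cite{Gro87} was modelled. Every hyperbolic group embeds quasi-isometrically in some $\hh^N$ (see \cite{BS00}), and a basic problem is to decide when this can be done equivariantly (see the survey \cite{Kap08}). There are obstructions: infinite groups with property (T) have no such action, and neither do uniform lattices in $\mathrm{SU}(n,1)$ for $n\geq 2$ (see \cite{CT89}). Positive results have been obtained one family at a time, mostly by means of arithmetic, reflections, or bending.

Actions on $\cat 0$ cubical complexes are much easier to come by. We say that a group is \textit{cubulated} if it acts \textit{geometrically} (i.e.\ properly and cocompactly by cubical isometries) on a $\cat 0$ cubical complex. Small cancellation groups, hyperbolic free-by-cyclic groups and random groups of low density are cubulated. Lafont and Ruffoni showed in \cite{LR24} that the same holds for the groups produced by the strict hyperbolization of Charney and Davis \cite{CD95}, so the class contains the fundamental groups of many exotic aspherical manifolds. By the work of Agol \cite{Ago13} and Haglund--Wise \cite{HW08}, cubulated hyperbolic groups are linear. In this work we show that all of them are Kleinian.

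\begin{theorem}\label{mainthm1}
Every cubulated Gromov hyperbolic group is isomorphic to a convex cocompact subgroup of $\isom(\hh^N)$, for some finite $N$.
\end{theorem}

Torsion is allowed, and there is no need to pass to a subgroup of finite index. The representation also remembers the cubulation from which it is built: the hyperplanes of the cubical complex become totally geodesic hyperplanes of $\hh^N$ (see Theorem~\ref{thm:realization}). This allows us to close up the quotient.

\begin{theorem}\label{mainthm2}
Let $G$ be a cubulated Gromov hyperbolic group. Then for some $N$ there is a uniform lattice $\Lambda<\isom(\hh^N)$ with the following properties.
\begin{enumerate}
\item $G$ is a convex cocompact subgroup and a retract of $\Lambda$.
\item If $G$ is torsion-free, then $\hh^N/\Lambda$ is a closed hyperbolic manifold.
\item $\Lambda$ is virtually compact special.
\end{enumerate}
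\end{theorem}

Conversely, a retract of a virtually compact special hyperbolic group is quasiconvex, hence hyperbolic and cubulated (see \S\ref{subsec:quasiconvex}). So \textit{the cubulated hyperbolic groups are exactly the retracts of the virtually compact special uniform real hyperbolic lattices.}

The closest earlier result that we know of is due to Douba, Fl\'echelles, Weisman and Zhu \cite{DFWZ23}, who proved that cubulated hyperbolic groups admit Anosov representations into Lie groups of higher rank. For hyperbolic right-angled Coxeter groups, Anosov representations into $\mathrm O(p,q)$ had been found in \cite{DGK18}. Theorem~\ref{mainthm1} brings the rank down to one. Cases of Theorem~\ref{mainthm1} known before include the groups acting on Fuchsian buildings in \cite{Bou97}, the polygons of finite groups in \cite{Kap05}, and the reflection groups in \cite{DLMR25}. To our knowledge it was open even for hyperbolic Coxeter groups, some of which cannot be realized as discrete reflection groups in any $\hh^N$ (see \cite{FT05}).

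\subsection{The main arguments}
Let $G$ act geometrically on a $\cat 0$ cubical complex $X$. We assign a reflection to each hyperplane of $X$, in such a way that crossing hyperplanes receive commuting reflections, and we multiply these reflections along edge-paths. This is the Haglund--Wise map to a right-angled Coxeter group followed by a reflection representation, which is also the starting point of \cite{DFWZ23}. In the usual approach, the Gram matrix has entries $\leq -1$ on pairs of disjoint hyperplanes. This guarantees discreteness, but gives no control on the signature.

We give up discreteness of the reflection group, and ask only that these entries be slightly negative, for hyperplanes up to a very large distance from each other. The main point is that this can be achieved in signature $(N,1)$, with a bound on the entries that does not depend on that distance.

\begin{proof}[Proof of Theorem~\ref{mainthm1}]
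The group $G*\zz$ is hyperbolic and cubulated, and it contains $G$ as a quasiconvex retract. After replacing $G$ with $G*\zz$, we may assume that $G$ is infinite and has no non-trivial finite normal subgroup.

The edges of the crossing graph of $X$ can be covered by a $G$-invariant family of trees, so that each hyperplane belongs to boundedly many of them (see Lemma~\ref{lem:trees}). Adding up Haagerup's kernels on these trees gives a bounded positive semidefinite kernel which equals $1$ on crossing pairs and is small on disjoint pairs (see Proposition~\ref{prop:kernel}). Separability transfers it to a finite quotient, and subtracting the constant kernel creates a single negative direction. This yields the Gram matrix (see Proposition~\ref{prop:gram}).

In the associated representation $\rho:G\to\isom(\hh^N)$, geodesics of $X$ develop to local quasi-geodesics, with constants independent of the scale (see Lemma~\ref{lem:growth}). Hence orbit maps are quasi-isometric embeddings (see Theorem~\ref{thm:realization}). So $\rho(G)$ is convex cocompact, and the kernel of $\rho$ is finite, hence trivial.
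\end{proof}

\begin{proof}[Proof of Theorem~\ref{mainthm2}]
We make the same reduction, which preserves the absence of torsion, and use the same faithful representation $\rho$. Its image lies in the commensurator of a uniform arithmetic lattice, and it preserves a locally finite arrangement of totally geodesic hyperplanes, which we call mirrors. To each consistent orientation of the mirrors we associate a closed arithmetic manifold, in which the adjacent mirrors close up to embedded hypersurfaces. The hypersurfaces in neighboring manifolds can be made to match exactly, together with all their intersections (see Proposition~\ref{prop:pieces}).

Cutting and regluing along them produces a hyperbolic manifold with a proper cocompact action of $G$. The lifts of this action form a uniform lattice $\Lambda$, which retracts to $\rho(G)$ with torsion-free kernel (see Theorem~\ref{thm:lattice}). Finally, $\Lambda$ is virtually compact special by Proposition~\ref{prop:special}.
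\end{proof}

When $X$ is a tree, the last construction is a form of the inbreeding of Agol \cite{Ago06} and Belolipetsky--Thomson \cite{BT11}. In general the pieces have corners, like the hyperbolizing pieces of \cite{CD95,BRR26}, but the angles need not be right. The pattern of the gluing is modelled on the canonical completion of \cite{HW08}. We obtain no useful bound on $N$, and we do not claim that $\Lambda$ is arithmetic.

\subsection{Applications}

\subsubsection{Metrics of negative curvature}
Gromov raised the question of which hyperbolic groups act properly and cocompactly on $\cat{-1}$ spaces (see \cite[\S 7.B]{Gro93}). A convex cocompact group acts in this way on a closed convex subset of $\hh^N$, so we get the following.

\begin{corollary}
Every cubulated Gromov hyperbolic group acts properly and cocompactly by isometries on a proper $\cat{-1}$ space.
\end{corollary}

This corollary and our main theorems apply to:
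\begin{itemize}
\item finitely presented $C'(1/6)$ groups (see \cite{Wis04});
\item hyperbolic free-by-cyclic groups (see \cite{HW15});
\item one-relator groups with torsion (see \cite{Wis21});
\item random groups at density less than $1/6$ (see \cite{OW11});
\item hyperbolic Coxeter groups (see \cite{NR03}).
\end{itemize}
The corollary was known for hyperbolic Coxeter groups by \cite{Mou88}, and for groups satisfying a uniform version of the $C'(1/6)$ condition by \cite{Bro16}.

\subsubsection{Aspherical manifolds and their boundaries}
A retraction of fundamental groups of aspherical complexes is induced by a homotopy retraction. Moreover, the limit set of a convex cocompact group is homeomorphic to its Gromov boundary.

\begin{corollary}
Let $B$ be a compact connected aspherical complex or manifold, with hyperbolic and virtually compact special fundamental group. Then $B$ is a homotopy retract of a closed real hyperbolic manifold, and the Gromov boundary of $\pi_1(B)$ is the limit set of a convex cocompact Kleinian group.
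\end{corollary}

By \cite{LR24}, one can take for $B$ any compact connected strict hyperbolization. This includes the negatively curved manifolds with non-zero rational Pontryagin classes from \cite{Ont20}, and the pseudomanifolds from \cite{Swi20} whose groups have trees of manifolds as boundaries. One can also take the Gromov--Thurston manifolds considered in \cite{Gir17}.

\subsubsection{Subgroups of closed hyperbolic manifold groups}
Finitely generated Kleinian groups in dimension $3$ are very well behaved. For instance, they are finitely presented, and they admit Cannon--Thurston maps (see \cite{Mj17}). By Theorem~\ref{mainthm2}, in high dimension one finds every subgroup of every cubulated hyperbolic group.

\begin{corollary}
There is a closed real hyperbolic manifold whose fundamental group contains:
\begin{enumerate}
\item a free subgroup of finite rank which has no Cannon--Thurston map;
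\item a finitely generated subgroup with unsolvable membership problem;
\item a subgroup which has a finite classifying space but is not hyperbolic.
\end{enumerate}
\end{corollary}
\begin{proof}
Subgroups of the first two kinds exist in torsion-free $C'(1/6)$ groups, by \cite{BR13} and \cite{Rip82}. Subgroups of the third kind exist in compact special hyperbolic groups, by \cite{IMM23,GM22}. Apply Theorem~\ref{mainthm2} to the free product of three such groups. Each factor is quasiconvex in $\Lambda$, so its boundary embeds in that of $\Lambda$, and a Cannon--Thurston map for $\Lambda$ would give one for the factor.
\end{proof}

\subsection*{Structure of the paper}
In \S\ref{sec:background} we fix terminology and state the results that we use. In \S\ref{sec:kernels} we construct the Gram matrix. The associated representation is studied in \S\ref{sec:representation}, and in \S\ref{sec:closing} we embed its image in a uniform lattice.

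\subsection*{Common terminology and notation}
\begin{itemize}
\item The cubical complex $X$, its dimension $D$, its set of hyperplanes $\hyp$ (\S\ref{subsec:hyperplanes}).
\item The field $\kk=\qq(\sqrt2)$, and the limit set $\Lim(J)$ of a group $J$ (\S\ref{subsec:kleinian}).
\item The kernel $\Theta$, the Gram matrix $Q$, the constant $\lambda$, the scale $L$ (\S\ref{subsec:gram}).
\item The representation $\rho$ and the equivariant map $\Phi$ (\S\ref{subsec:definition}).
\item The mirror $M_h$ of a hyperplane $h$, and the set $\mirrors$ of mirrors (\S\ref{subsec:mirrors}).
\item A sheet $v\in\sheets$ and its set of adjacent mirrors $\mirrors_v$ (\S\ref{subsec:sheets}).
\item A flat $F$, and the piece $Y_v=\hh^N/J_v$ (\S\ref{subsec:pieces}).
\end{itemize}

\section{Cubical complexes and Kleinian groups}\label{sec:background}

This section contains background material. From now on, $G$ is an infinite hyperbolic group acting geometrically on a $\cat 0$ cubical complex $X$ of dimension $D$.

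\subsection{Hyperplanes}\label{subsec:hyperplanes}
We refer to \cite{Sag95,HW08} for the following facts. Let $\hyp$ be the set of hyperplanes of $X$, and give $X^{(0)}$ the edge-path metric $d$. An edge-path is a geodesic if and only if it crosses no hyperplane twice. Two distinct hyperplanes either \textit{cross} or are \textit{disjoint}.

A vertex is \textit{adjacent} to $h\in\hyp$ if it lies on an edge dual to $h$. Two vertices adjacent to $h$ on the same side are joined by an edge-path all of whose hyperplanes cross $h$. We write $d(x,h)$ for the distance from a vertex $x$ to the set of vertices adjacent to $h$. A geodesic realizing this distance crosses only hyperplanes disjoint from $h$.

We say that two hyperplanes are \textit{$L$-close} if some edge-path of length at most $L$ crosses both. Crossing hyperplanes are $2$-close. For each $L$ there are finitely many $G$-orbits of $L$-close pairs.

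\begin{lemma}\label{lem:chain}
A geodesic of length $n$ crosses at least $n/D$ pairwise disjoint hyperplanes.
\end{lemma}
\begin{proof}
Declare $h<k$ if $h$ and $k$ are disjoint and the geodesic crosses $h$ first. This is a partial order. An antichain consists of pairwise crossing hyperplanes, so it has at most $D$ elements. By Dilworth's theorem the $n$ hyperplanes are covered by $D$ chains.
\end{proof}

\subsection{Quasiconvex subgroups}\label{subsec:quasiconvex}
Stabilizers of hyperplanes and of half-spaces are quasiconvex in $G$. In any hyperbolic group, the intersection of two quasiconvex subgroups is quasiconvex, and its limit set is the intersection of their limit sets (see \cite{GMRS98}). A subgroup $A<G$ is \textit{separable} if every finite subset of $G\setminus A$ is disjoint from $G'A$, for some normal subgroup $G'$ of finite index.

\begin{theorem}[\cite{Ago13,HW08}]\label{thm:agol}
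A cubulated hyperbolic group is virtually compact special. Its quasiconvex subgroups are separable and virtually compact special.
\end{theorem}

Conversely, a virtually compact special hyperbolic group is cubulated (see \cite{Wis21}, or use the criterion of \cite{BW12}). Separability of hyperplane stabilizers, applied to one pair from each orbit, has the following consequence.

\begin{lemma}\label{lem:distinct}
For each $L$ there is a normal subgroup $G'<G$ of finite index such that distinct $L$-close hyperplanes lie in distinct $G'$-orbits.
\end{lemma}

We will also use a combination theorem of Gitik.

\begin{theorem}[{\cite[Theorem 1]{Git99}}]\label{thm:gitik}
Let $A_0,B_0$ be quasiconvex subgroups of a hyperbolic group. There is a constant $c$ with the following property. Let $A<A_0$ and $B<B_0$ be quasiconvex subgroups with $A\cap B=A_0\cap B_0$, such that all elements of $A\cup B$ of word length less than $c$ lie in $A\cap B$. Then $\langle A,B\rangle$ is quasiconvex, and naturally isomorphic to $A*_{A\cap B}B$.
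\end{theorem}

\subsection{Kleinian groups}\label{subsec:kleinian}
Let $J<\isom(\hh^N)$ be discrete, with limit set $\Lim(J)$. It is \textit{convex cocompact} if it acts cocompactly on a non-empty closed convex set. Equivalently, $J$ is finitely generated and its orbit maps are quasi-isometric embeddings. Equivalently, $(\overline{\hh^N}\setminus \Lim(J))/J$ is compact (see \cite{Bow93}). Finite groups and uniform lattices are included.

The hyperbolicity constant of $\hh^N$ does not depend on $N$. So the local-to-global principle and the stability of quasi-geodesics take the following form.

\begin{lemma}[{\cite[Chapter 3]{CDP90}}]\label{lem:local-global}
For each $\mu>0$ there are $L_0,R_0,\mu_0>0$, independent of $N$, such that the following holds. Let $p_0,\dots,p_n\in\hh^N$ satisfy $\mu|i-j|\leq d(p_i,p_j)\leq 2|i-j|$ whenever $|i-j|\leq L_0$. Then $d(p_0,p_n)\geq \mu_0n-R_0$, and each $p_i$ is within $R_0$ of the segment $[p_0,p_n]$.
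\end{lemma}

The next lemma is the usual coarse Helly property.

\begin{lemma}\label{lem:helly}
Consider a family of pairwise intersecting closed convex subsets of $\hh^N$, all but finitely many of which contain a point $p$. Then some point is within distance $4$ of all of them.
\end{lemma}
\begin{proof}
Let $A$ be a member farthest from $p$, and let $B$ be any member. Let $a\in A$ and $b\in B$ be the points closest to $p$, and let $w\in A\cap B$. The angles $\angle_a(p,w)$ and $\angle_b(p,w)$ are at least $\pi/2$ when defined, so $a,b$ are within distance $1$ of points $a',b'\in[p,w]$. Since $d(p,b)\leq d(p,a)$, the point $a'$ is within distance $2$ of $[b',w]$. This segment lies in the $1$-neighborhood of $B$, so $d(a,B)\leq 4$.
\end{proof}

Let $\kk=\qq(\sqrt 2)\subset\rr$. A quadratic space $V$ over $\kk$ is \textit{admissible} if it has signature $(N,1)$ and its Galois conjugate is positive definite. Then $V$ is anisotropic, so all its $\kk$-subspaces are non-degenerate. We realize $\hh^N$ as a component of the set $\langle p,p\rangle=-1$ in $V\otimes_\kk\rr$, and write $\oo(V)$ for the group of $\kk$-linear isometries that preserve this component.

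The stabilizer in $\oo(V)$ of a $\zz[\sqrt 2]$-lattice of $V$ is a uniform lattice in $\isom(\hh^N)$. Any two such groups are commensurable. If $\Gamma$ has finite index in one of them and $F\subseteq \hh^N$ is a totally geodesic subspace defined over $\kk$, then
\[
\Gamma(F)=\{\gamma\in\Gamma \mid \gamma \text{ fixes } F^\perp \text{ pointwise}\}
\]
acts cocompactly on $F$. Here $F^\perp$ is the orthogonal complement of the linear span of $F$. By \cite{BHW11}, $\Gamma$ is virtually compact special, and its convex cocompact subgroups are separable.

\section{Kernels on the set of hyperplanes}\label{sec:kernels}

The goal of this section is Proposition~\ref{prop:gram}, which provides the Gram matrix. We construct trees of hyperplanes in \S\ref{subsec:trees}, attach kernels to them in \S\ref{subsec:periodic}, and combine these kernels in \S\ref{subsec:gram}.

A \textit{kernel} is a symmetric function $\Theta:\hyp\times\hyp\to\rr$. It is \textit{positive} if its restrictions to finite sets are positive semidefinite matrices, and \textit{invariant} if $\Theta(gh,gk)=\Theta(h,k)$ for all $g\in G$. It is \textit{periodic} if it is pulled back from the finite set $\hyp/G'$, for some normal subgroup $G'<G$ of finite index. An invariant kernel is \textit{locally periodic} if on each finite subset of $\hyp$ it coincides with some positive, invariant, periodic kernel. This property is preserved by linear combinations with positive coefficients.

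\subsection{Trees of hyperplanes}\label{subsec:trees}
A hyperplane usually crosses infinitely many others. So the adjacency matrix of the crossing graph is unbounded, and cannot be made positive by adding a diagonal matrix. On a tree, however, there are useful positive kernels regardless of the valence. This motivates the next lemma.

\begin{lemma}\label{lem:trees}
Let $h,k$ be crossing hyperplanes. There are subgroups $S<G_1<G$, with $S$ quasiconvex and $G_1$ of finite index, such that the following hold.
\begin{enumerate}
\item\label{item:tree} The graph $T$ with vertices $Sh\cup Sk\subseteq\hyp$ and edges $\{sh,sk\}$, $s\in S$, is a tree. Its edge stabilizers in $S$ are quasiconvex in $G$.
\item\label{item:precise} If $a\in G_1$ and $aT$ shares a vertex with $T$, then $a\in S$.
\item\label{item:multiplicity} Each hyperplane belongs to $gT$ for at most $[G:G_1]$ cosets $gS$.
\end{enumerate}
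\end{lemma}
\begin{proof}
By Lemma~\ref{lem:distinct}, there is a subgroup $G_0$ of finite index with $k\notin G_0h$. Let $A_0,B_0$ be the stabilizers of $h,k$ in $G_0$, and let $c$ be given by Theorem~\ref{thm:gitik}. Since $A_0\cap B_0$ is separable, it is contained in a subgroup $G_1<G_0$ of finite index which has no other elements of length less than $c$. Put $A=A_0\cap G_1$ and $B=B_0\cap G_1$. Then $S=\langle A,B\rangle=A*_{A\cap B}B$ is quasiconvex.

The stabilizers of $h$ and $k$ in $G_1$, hence in $S$, are $A$ and $B$. Moreover $Sh\cap Sk=\varnothing$. Thus $T$ is the Bass--Serre tree of the amalgam, which proves \eqref{item:tree}. In \eqref{item:precise}, the element $a\in G_0$ cannot carry a vertex of $Sh$ to one of $Sk$, or conversely. So we may assume that $ash=s'h$ with $s,s'\in S$. Then $s'^{-1}as\in A$, and $a\in S$. By \eqref{item:precise}, distinct cosets $gS$ whose trees share a vertex lie in distinct cosets of $G_1$. This gives \eqref{item:multiplicity}.
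\end{proof}

\subsection{Passing to finite quotients}\label{subsec:periodic}
Let $S,G_1,T$ be as in Lemma~\ref{lem:trees}, and let $0<t<1$. The kernel $t^{d_T}$ on $T$ is the one used by Haagerup in \cite{Haa79}. We sum its translates, and define an invariant kernel on $\hyp$ by
\[
\Theta_T(u,w)=\sum_{gS \,:\, u,w\in gT} t^{\,d_T(g^{-1}u,\,g^{-1}w)}.
\]
The sum has at most $[G:G_1]$ terms.

\begin{lemma}\label{lem:periodic}
The kernel $\Theta_T$ is locally periodic.
\end{lemma}
\begin{proof}
Fix a finite set $\mathcal F\subset\hyp$. Let $g_1S,\dots,g_mS$ be the cosets whose trees meet $\mathcal F$. Let $T_0\subseteq T$ be a finite subtree containing all the sets $T\cap g_i^{-1}\mathcal F$.

We first work on $T$. Since edge stabilizers are separable, there is a normal subgroup $S_1<S$ of finite index such that the edges of $T_0$ lie in distinct $S_1$-orbits. Let $E$ be the finite set of $S_1$-orbits of edges of $T$. For vertices $u,w$ of $T$, let $c(u,w)\in(\zz/2)^E$ count modulo $2$ the edges of each orbit on a path from $u$ to $w$. Then $c(u,w)+c(w,z)=c(u,z)$. Put
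\[
\theta(u,w)=t^{|c(u,w)|},
\]
where $|\cdot|$ is the number of non-zero coordinates. This function is $S$-invariant, and it equals $t^{d_T}$ on $T_0$. It is a product, indexed by $E$, of pullbacks of the positive definite matrix $\left(\begin{smallmatrix}1&t\\t&1\end{smallmatrix}\right)$. So it is positive semidefinite by the Schur product theorem.

The map $s\mapsto c(u,su)$ is a homomorphism on $S_1$, independent of $u$. Its kernel $S_2$ has finite index in $S$, and $\theta(su,w)=\theta(u,w)$ for $s\in S_2$.

Both $S$ and $S_2$ are quasiconvex, hence separable in $G$. So there is a normal subgroup $G'<G$ of finite index such that
\[
G'<G_1,\qquad G'\cap S<S_2,\qquad\text{and the cosets } g_iG'S \text{ are pairwise distinct}.
\]
Set $\theta'(au,bw)=\theta(u,w)$ for $a,b\in G'$ and $u,w\in T$, and set $\theta'=0$ on all other pairs of hyperplanes. This is well defined: if $a\in G'$ carries a vertex of $T$ into $T$, then $a\in G'\cap S<S_2$ by \eqref{item:precise} in Lemma~\ref{lem:trees}. The kernel $\theta'$ is positive, periodic, and invariant under $G'S$. Therefore
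\[
\Theta'(u,w)=\sum_{g\in G/G'S}\theta'(g^{-1}u,g^{-1}w)
\]
is positive, periodic and invariant.

Now let $u,w\in\mathcal F$. If the term indexed by $g$ is non-zero, then $u,w\in gG'T$. Hence there are $g_i,g_j\in gG'S$ with $u\in g_iT$ and $w\in g_jT$, and our choice of $G'$ forces $i=j$. So the non-zero terms correspond bijectively to the indices $i$ with $u,w\in g_iT$. Since $\theta=t^{d_T}$ on $T_0$, we get $\Theta'(u,w)=\Theta_T(u,w)$.
\end{proof}

\subsection{The Gram matrix}\label{subsec:gram}

\begin{proposition}\label{prop:kernel}
There is a locally periodic kernel $\Theta$ such that $\Theta(h,k)=1$ if $h$ and $k$ cross, and $\Theta(h,k)\leq 1/5$ if they are disjoint.
\end{proposition}
\begin{proof}
Let $\{h_i,k_i\}$, $i=1,\dots,r$, represent the orbits of unordered crossing pairs. If $r=0$, take $\Theta=0$. Otherwise let $T_i$ be the tree given by Lemma~\ref{lem:trees} for the $i$-th pair, and let $\kappa$ bound the corresponding indices $[G:G_1]$. Let $n_i\geq 1$ be the number of cosets for which $\{h_i,k_i\}$ is an edge of the translate of $T_i$. Set
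\[
t=\frac{1}{6r\kappa},\qquad \Theta_i=\frac{1}{tn_i}\,\Theta_{T_i}.
\]
For $u\neq w$, each term of $\Theta_{T_i}(u,w)$ equals $t$ if $\{u,w\}$ is an edge of the relevant tree, and is at most $t^2$ otherwise. All edges of all translates of $T_i$ lie in the orbit of $\{h_i,k_i\}$. So, off the diagonal, $\Theta_i$ is the indicator function of this orbit plus an error in $[0,\frac{1}{6r}]$.

It follows that the $r\times r$ matrix $(\Theta_j(h_i,k_i))$ is within $1/6$ of the identity in the $\ell^\infty$ operator norm. Hence the equations $\sum_j a_j\Theta_j(h_i,k_i)=1$ have a solution with $|a_j-1|\leq 1/5$. The kernel $\Theta=\sum_j a_j\Theta_j$ is locally periodic by Lemma~\ref{lem:periodic}. It equals $1$ on crossing pairs, and on disjoint pairs it is at most $r\cdot\frac65\cdot\frac1{6r}=\frac15$.
\end{proof}

\begin{remark}[Hyperbolicity is needed]
No such kernel exists for $\zz^2$ acting on the square tiling of the plane. Indeed, give the coefficient $1$ to $n$ horizontal hyperplanes and $-1$ to $n$ vertical ones. The quadratic form would take a value at most $O(n)+\frac25n^2-2n^2$ on this vector, which is negative for large $n$.
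\end{remark}

We denote by $\mathbf 1$ the square matrix with all entries equal to $1$. In the next statement it is essential that $\lambda$ does not depend on $L$.

\begin{proposition}\label{prop:gram}
There is $\lambda\in(0,1]$ with the following property. For every $L\geq 2$ there are a normal subgroup $G'<G$ of finite index and a $G$-invariant symmetric matrix $Q$ over $\kk$, indexed by $\hyp/G'$, such that:
\begin{enumerate}
\item\label{item:zero} $Q(h,h)=1$, and $Q(h,k)=0$ if $h$ and $k$ cross;
\item\label{item:negative} $Q(h,k)<-\lambda/2$ if $h$ and $k$ are disjoint and $L$-close;
\item\label{item:definite} $Q+\lambda\mathbf 1$ is positive definite;
\item\label{item:conjugate} the Galois conjugate of $Q$ is positive definite.
\end{enumerate}
\end{proposition}
\begin{proof}
Let $\Theta$ be given by Proposition~\ref{prop:kernel}. Since $\hyp/G$ is finite, we can fix $\lambda\in(0,1]$ with $\lambda\Theta(h,h)\leq 1$ for all $h$. Given $L$, there is a positive invariant periodic kernel $\Theta'$ which agrees with $\Theta$ on a finite set containing representatives of all $L$-close pairs. By invariance, the two kernels agree on all these pairs, including the diagonal ones. Choose $G'$ so that $\Theta'$ descends to $\hyp/G'$ and Lemma~\ref{lem:distinct} holds.

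Let $Q_0$ be the real matrix with diagonal entries $1$ and off-diagonal entries $\lambda(\Theta'(h,k)-1)$. It satisfies \eqref{item:zero} and \eqref{item:negative}. It also satisfies \eqref{item:definite}, because $Q_0+\lambda\mathbf 1$ is the sum of $\lambda\Theta'$ and a diagonal matrix with entries $1+\lambda-\lambda\Theta(h,h)>0$.

The two real embeddings make $\kk$ dense in $\rr^2$. On each $G$-orbit of unordered pairs of distinct indices where $Q_0$ is non-zero, replace its value by a nearby element of $\kk$ whose conjugate is close to $0$. Conditions \eqref{item:negative} and \eqref{item:definite} are open, so they persist. The conjugate matrix is close to the identity, which gives \eqref{item:conjugate}.
\end{proof}

\section{The reflection representation}\label{sec:representation}

In this section we turn the Gram matrix into a convex cocompact representation. Let $\lambda$ be as in Proposition~\ref{prop:gram}, put $\mu=\frac1D\log(1+\lambda)$, and let $L_0,R_0,\mu_0$ be given by Lemma~\ref{lem:local-global}. Choose an integer $L$ with
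\begin{equation}\label{eq:scale}
L\geq L_0,\qquad L\geq \frac{6D}{\lambda},\qquad \frac{\sqrt\lambda}{2}\,e^{\mu(L-1)}\geq\sinh(R_0+2).
\end{equation}
Only now do we choose $G'$ and $Q$, by applying Proposition~\ref{prop:gram} to this $L$.

\subsection{The construction}\label{subsec:definition}
Let $V$ be the $\kk$-vector space with basis $\hyp/G'$. We write $e_h$ for the basis vector determined by $h\in\hyp$, and set $\langle e_h,e_k\rangle=Q(h,k)$. The group $G$ acts on $V$ by the isometries $\pi(g)e_h=e_{gh}$. Let $N=\dim V-1$.

\begin{lemma}\label{lem:signature}
The space $V$ is admissible. Moreover, there is a $\pi(G)$-invariant vector $o\in V\otimes_\kk\rr$ with $\langle o,o\rangle=-1$ and $\langle o,e_h\rangle=-s$ for all $h$, where $\sqrt\lambda/2\leq s<1$.
\end{lemma}
\begin{proof}
By \eqref{item:definite} in Proposition~\ref{prop:gram}, the form is positive definite on the hyperplane $V_0$ of vectors whose coordinates sum to zero. Since $X$ is unbounded, Lemma~\ref{lem:chain} and \eqref{eq:scale} provide $m\geq 6/\lambda$ hyperplanes which are pairwise disjoint and $L$-close. The sum $z$ of their basis vectors satisfies
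\[
\langle z,z\rangle\leq m-\frac\lambda2\,m(m-1)\leq-\frac\lambda4\,m^2 .
\]
So the signature is $(N,1)$, and $V$ is admissible by \eqref{item:conjugate}.

The line $V_0^\perp$ is negative. It is spanned by a unique vector $o$ such that $\langle o,o\rangle=-1$ and $\langle o,e_h\rangle=-s<0$, where $s$ does not depend on $h$. By uniqueness, $o$ is invariant. Since $\langle z,z\rangle\geq-\langle z,o\rangle^2=-s^2m^2$, we have $s^2\geq\lambda/4$. Finally, the coordinates of $o$ sum to $1/s$. Evaluating $Q+\lambda\mathbf 1$ on $o$ gives $-1+\lambda/s^2>0$, so $s^2<\lambda\leq 1$.
\end{proof}

We take for $\hh^N$ the component containing $o$. Let $r_h\in\oo(V)$ be the reflection $r_h(p)=p-2\langle p,e_h\rangle e_h$. If an edge-path from $x$ to $y$ crosses $h_1,\dots,h_n$ in this order, we define
\[
P(x,y)=r_{h_1}\cdots r_{h_n}.
\]
This does not depend on the path, because $X$ is simply connected, $r_h^2=1$, and $r_h$ commutes with $r_k$ when $h$ crosses $k$. We have
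\[
P(x,y)P(y,z)=P(x,z),\qquad \pi(g)P(x,y)\pi(g)^{-1}=P(gx,gy).
\]
Fix a base vertex $x_*$, and define
\[
\rho(g)=P(x_*,gx_*)\,\pi(g),\qquad \Phi(x)=P(x_*,x)\,o .
\]
By the identities above, $\rho:G\to\oo(V)$ is a homomorphism and $\Phi:X^{(0)}\to\hh^N$ is $\rho$-equivariant.

\subsection{Growth along geodesics}
The following computation is related to the equivariant embeddings of trees in infinite-dimensional hyperbolic space from \cite{BIM05}, for which the hyperbolic cosine of the distance is exactly exponential.

\begin{lemma}\label{lem:growth}
Let $x,y$ be vertices of $X$ at distance $n$.
\begin{enumerate}
\item\label{item:distance} If $n\leq L$, then $\mu n\leq d(\Phi(x),\Phi(y))\leq 2n$.
\item\label{item:height} If $n<L$, and $y$ is adjacent to $h$ and realizes $d(x,h)$, then
\[
-\langle P(y,x)o,e_h\rangle\geq se^{\mu n}.
\]
\end{enumerate}
\end{lemma}
\begin{proof}
Consider a geodesic of length at most $L$ which starts at $x$ and crosses $h_1,h_2,\dots$ in this order. Put $p_0=o$, $p_j=r_{h_j}p_{j-1}$, and $c_j=-\langle p_{j-1},e_{h_j}\rangle$. Then
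\[
p_j=o+2\sum_{i\leq j}c_ie_{h_i},\qquad c_j=s-2\sum_{i<j}Q(h_i,h_j)\,c_i .
\]
The hyperplanes $h_i$ are distinct and $L$-close, so $Q(h_i,h_j)\leq 0$ for $i<j$. By induction all the $c_j$ are positive, and
\[
c_j\geq s+\lambda\sum_{i<j,\ h_i\cap h_j=\varnothing}c_i .
\]
If $h_{j_1},\dots,h_{j_m}$ are pairwise disjoint, with $j_1<\dots<j_m$, a second induction gives
\begin{equation}\label{eq:chain}
c_{j_a}\geq s(1+\lambda)^{a-1}\qquad\text{for } a=1,\dots,m.
\end{equation}

For \eqref{item:distance}, take a geodesic from $x$ to $y$, and use Lemma~\ref{lem:chain} to get $m\geq n/D$. We have $p_n=P(y,x)o$, so $\delta=d(\Phi(x),\Phi(y))$ equals $d(o,p_n)$. Therefore
\[
\cosh\delta=1+2s\sum_{j\leq n}c_j\geq 1+\frac{2s^2}{\lambda}\big((1+\lambda)^m-1\big)\geq\frac{1+(1+\lambda)^m}{2}.
\]
Hence $e^\delta\geq2\cosh\delta-1\geq e^{\mu n}$. When $n=1$ we have $\cosh\delta=1+2s^2<3$, so $\delta<2$. The upper bound follows from the triangle inequality.

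For \eqref{item:height}, extend the geodesic by the edge at $y$ dual to $h=h_{n+1}$. Since $h$ is disjoint from $h_1,\dots,h_n$, we can add it to the family $h_{j_1},\dots,h_{j_m}$. Then \eqref{eq:chain} gives $c_{n+1}\geq s(1+\lambda)^m\geq se^{\mu n}$.
\end{proof}

\subsection{Mirrors}\label{subsec:mirrors}
If $y$ is adjacent to $h$, put $\nu(y,h)=P(x_*,y)e_h\in V$. The reflection $r_k$ fixes $e_h$ when $k$ crosses $h$, and $r_he_h=-e_h$. So $\nu(y,h)$ depends only on the side of $h$ that contains $y$, and the two sides give opposite vectors. We define the \textit{mirror} of $h$ to be the totally geodesic hyperplane
\[
M_h=\hh^N\cap\nu(y,h)^\perp .
\]
It is defined over $\kk$, and $\rho(g)M_h=M_{gh}$. Let $\mirrors$ be the set of all mirrors.

\begin{theorem}\label{thm:realization}
The following hold.
\begin{enumerate}
\item\label{item:qi} $\Phi$ is a quasi-isometric embedding. In particular, $\rho$ has finite kernel and convex cocompact image.
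\item\label{item:separate} No mirror meets $\Phi(X^{(0)})$. The mirror $M_h$ separates $\Phi(x)$ from $\Phi(x')$ if and only if $h$ separates $x$ from $x'$.
\item\label{item:locfin} For each $R$, the number of mirrors within distance $R$ of $\Phi(x)$ is finite, and bounded independently of $x$.
\end{enumerate}
\end{theorem}
\begin{proof}
Statement \eqref{item:qi} follows from \eqref{item:distance} in Lemma~\ref{lem:growth} and Lemma~\ref{lem:local-global}, applied to the vertices of any geodesic of $X$.

Let $x$ be a vertex, let $h\in\hyp$, and let $y$ be adjacent to $h$ with $d(x,y)=d(x,h)=n$. Put $\nu=\nu(y,h)$. Let $f:\hh^N\to\rr$ be the distance to the closed half-space $\{\langle \cdot,\nu\rangle\geq0\}$. This function is convex, and $\sinh f(p)=-\langle p,\nu\rangle$ wherever the right side is positive. We claim that $f(\Phi(x))$ is positive, and bounded below by a function of $n$ which tends to infinity. The first assertion gives \eqref{item:separate}. The second gives \eqref{item:locfin}, since $X$ is uniformly locally finite.

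If $n<L$, then $\sinh f(\Phi(x))\geq se^{\mu n}$ by \eqref{item:height} in Lemma~\ref{lem:growth}. Suppose that $n\geq L$, and let $x'$ be the vertex at distance $L-1$ from $y$ on a geodesic from $y$ to $x$. The same estimate and \eqref{eq:scale} give $f(\Phi(x'))\geq R_0+2$. By Lemma~\ref{lem:local-global}, the segment $[\Phi(y),\Phi(x)]$ contains a point $w$ within $R_0$ of $\Phi(x')$. Thus $f(w)\geq 2$ and $d(\Phi(y),w)\leq 2L+R_0$. On the other hand $\sinh f(\Phi(y))=s$, so $f(\Phi(y))<1$. By convexity,
\[
f(\Phi(x))\geq\frac{d(\Phi(y),\Phi(x))}{2L+R_0}>0 .
\]
The numerator is at least $\mu_0n-R_0$, which proves the claim.
\end{proof}

\begin{remark}[Mirrors cross more often than hyperplanes]
By \eqref{item:separate}, distinct hyperplanes have distinct mirrors. Crossing hyperplanes have orthogonal mirrors. But the mirrors of disjoint hyperplanes may also intersect, at angles over which we have little control. For this reason the group generated by the reflections need not be discrete.
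\end{remark}

\section{Closing up}\label{sec:closing}

In this section we assume that $\rho$ is faithful, and we identify $G$ with $\rho(G)<\oo(V)$. We introduce an indexing set for the pieces in \S\ref{subsec:sheets}, construct the pieces in \S\ref{subsec:pieces}, and glue them in \S\ref{subsec:gluing}.

\subsection{Sheets}\label{subsec:sheets}
A \textit{sheet} is a choice, for each mirror, of one of the two open half-spaces that it bounds, such that any two chosen half-spaces intersect and all but finitely many contain $o$. The set $\sheets$ of sheets is the vertex set of Sageev's cubical complex \cite{Sag95} dual to $\mirrors$. The distance between two sheets is the number of mirrors on which they differ. A point $p$ lying on no mirror defines a sheet $v_p$, made of the half-spaces containing $p$. By Theorem~\ref{thm:realization}, the map $x\mapsto v_{\Phi(x)}$ is an isometric embedding $X^{(0)}\to\sheets$.

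For a finite set $\tau$ of mirrors, let $v^\tau$ be obtained from $v$ by reversing the choice at each member of $\tau$. We write $v^M$ if $\tau=\{M\}$. Let $\mirrors_v$ be the set of mirrors $M$ such that $v^M$ is a sheet.

Let $C$ be the open $1$-neighborhood of the convex hull of $\Phi(X^{(0)})$. It is convex, $G$-invariant, and within bounded distance of $\Phi(X^{(0)})$. Let $C_v$ be the closure of $\{p\in C\mid v_p=v\}$, which may be empty.

\begin{lemma}\label{lem:sheets}
The following hold.
\begin{enumerate}
\item\label{item:finite} $G$ acts on $\sheets$ with finitely many orbits and finite stabilizers. Each $\mirrors_v$ is finite, and each $C_v$ is compact.
\item\label{item:square} If $M\in\mirrors_v$, then $\mirrors_v$ and $\mirrors_{v^M}$ have the same members meeting $M$.
\item\label{item:through} Every mirror through a point of $C_v$ belongs to $\mirrors_v$.
\end{enumerate}
\end{lemma}
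\begin{proof}
Every half-space bounded by a mirror meets $C$. Apply Lemma~\ref{lem:helly} to the closures of $C$ and of the half-spaces of $v$. We get a vertex $x$ such that $\Phi(x)$ is within $R$ of all these half-spaces, where $R$ does not depend on $v$. So $v$ differs from $v_{\Phi(x)}$ only on mirrors within distance $R$ of $\Phi(x)$, and there are boundedly many of those. Since $G$ acts geometrically on $X$, it follows that $\sheets/G$ is finite, that stabilizers are finite, and that balls in $\sheets$ are finite. In particular $\mirrors_v$ is finite. If $p\in C$ and $v_p=v$, then $p$ is uniformly close to some $\Phi(x)$ with $v_{\Phi(x)}$ uniformly close to $v$. This leaves finitely many choices for $x$, so $C_v$ is bounded.

Two distinct intersecting m\hspace{0pt}irrors cut $\hh^N$ into four non-empty quadrants. Hence, if $M,M'\in\mirrors_v$ are distinct and intersect, then $v^{\{M,M'\}}$ is a sheet. This proves \eqref{item:square}. For \eqref{item:through}, let $p\in C_v\cap M$. Any half-space of $v$ not bounded by $M$ either contains $p$ or is bounded by a mirror through $p$. In both cases it meets both sides of $M$, so $v^M$ is a sheet.
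\end{proof}

A \textit{flat} of $v$ is a non-empty intersection of members of $\mirrors_v$. We also regard $\hh^N$ as a flat of $v$. By \eqref{item:square}, the sheets $v$ and $v^M$ have the same flats inside $M$.

\subsection{The arithmetic pieces}\label{subsec:pieces}
For one sheet $v$ in each orbit, choose a $\zz[\sqrt2]$-lattice of $V$ invariant under the finite stabilizer of $v$. Let $\Gamma_v<\oo(V)$ be the principal congruence subgroup of level $3$ for this lattice, which is torsion-free. Extend the definition to all sheets by $\Gamma_{gv}=g\Gamma_vg^{-1}$.

If $J<\oo(V)$ and $F$ is a flat, we denote by $J(F)$ the subgroup that fixes $F^\perp$ pointwise. Note that $F\subseteq F'$ implies $J(F)\subseteq J(F')$. Given a subgroup $J_v<\Gamma_v$, we say that a point $p\in\hh^N$ is \textit{$v$-standard} if
\[
\gamma\in J_v,\quad M\in\mirrors_v,\quad p\in\gamma M\qquad\Longrightarrow\qquad\gamma\in J_v(M).
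\]
A \textit{system} is a family of convex cocompact subgroups $J_v<\Gamma_v$, for $v\in\sheets$, such that:
\begin{itemize}
\item[(S1)] $J_{gv}=gJ_vg^{-1}$ for all $g\in G$;
\item[(S2)] each $J_v$-orbit contains a $v$-standard point, and each point of $C_v$ is $v$-standard;
\item[(S3)] $J_v(M)=J_{v^M}(M)$ for all $M\in\mirrors_v$.
\end{itemize}
We put $Y_v=\hh^N/J_v$. Condition (S2) says that the mirrors acquire no new intersections in $Y_v$, in the following sense.

\begin{lemma}\label{lem:clean}
In a system, let $F,F'$ be flats of $v$, and let $\gamma\in J_v$. If $F\cap\gamma F'\neq\varnothing$, then $\gamma\in J_v(F)J_v(F')$.
\end{lemma}
\begin{proof}
Write a point of the intersection as $\gamma_0p$, with $\gamma_0\in J_v$ and $p$ standard. Then $p\in\gamma_0^{-1}M$ for each $M\in\mirrors_v$ containing $F$. The normals of these mirrors span $F^\perp$, so $\gamma_0\in J_v(F)$. In the same way, $\gamma_0^{-1}\gamma\in J_v(F')$.
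\end{proof}

In particular, $F/J_v(F)$ embeds in $Y_v$. For $M\in\mirrors_v$ we get an embedded two-sided totally geodesic hypersurface $\Sigma_{v,M}=M/J_v(M)$.

We now close up the flats, one dimension at a time. Each step is a Klein--Maskit combination, similar to the virtual amalgams in \cite{BC08}.

\begin{proposition}\label{prop:pieces}
There is a system in which every $Y_v$ is a closed manifold.
\end{proposition}
\begin{proof}
Call a system \textit{$k$-closed} if $F/J_v(F)$ is compact for every $v$ and every flat $F$ of $v$ with $\dim F\leq k$. The trivial groups form a $0$-closed system, and we want an $N$-closed one. So we start with a $(k-1)$-closed system, where $1\leq k\leq N$, and enlarge it to a $k$-closed system.

\smallskip
\textit{Step 1: the ends of the $k$-dimensional flats are isolated.}
Fix $v$, and write $J=J_v$, $\Omega=\overline{\hh^N}\setminus\Lim(J)$, and $\overline Y_v=\Omega/J$. Let $F$ be a flat of $v$, with ideal boundary $\partial F$ and closure $\overline F=F\cup\partial F$. The group $J(F)=J\cap\Gamma_v(F)$ is an intersection of quasiconvex subgroups of $\Gamma_v$. So it is convex cocompact, with limit set $\partial F\cap\Lim(J)$. Consequently $(\overline F\cap\Omega)/J(F)$ is compact, and the $J$-translates of $\overline F\cap\Omega$ are locally finite in $\Omega$.

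Let $\dim F=k$, let $F'$ be any flat of $v$, and let $\gamma\in J$. We claim that
\begin{equation}\label{eq:isolated}
\partial F\cap\gamma\,\partial F'\cap\Omega\neq\varnothing\quad\Longrightarrow\quad F\subseteq F'\ \text{ and }\ \gamma\in J(F').
\end{equation}
Let $\xi$ be a point of the intersection. The linear spans of $F$ and $\gamma F'$ meet in a subspace which is defined over $\kk$, hence non-degenerate, and which contains the isotropic line $\xi$. So $F\cap\gamma F'$ is non-empty and has $\xi$ as an ideal point. By Lemma~\ref{lem:clean}, it is a $J(F)$-translate of the flat $F\cap F'$. If this flat had dimension less than $k$, its ideal boundary would lie in $\Lim(J)$, contradicting $\xi\in\Omega$. Hence $F\subseteq F'$, and $\gamma\in J(F)J(F')=J(F')$.

For $\dim F=k$, let $\widetilde E_F$ be the closed $r$-neighborhood in $F$ of a non-empty closed convex set on which $J(F)$ acts cocompactly. Put $E_F=\widetilde E_F/J(F)$. Let $\operatorname{pr}_F:\overline{\hh^N}\to\overline F$ be the orthogonal projection, and let
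\[
U_F=\operatorname{pr}_F^{-1}\big((\overline F\cap\Omega)\setminus\inter\widetilde E_F\big)\big/J(F).
\]
As $r\to\infty$, these compact sets decrease to $(\partial F\cap\Omega)/J(F)$. By \eqref{eq:isolated}, this limit injects in $\overline Y_v$, and the limits for different flats have disjoint images. Moreover, $\partial F\cap\Omega$ misses the closure of $\gamma M$, for $\gamma\in J$ and $M\in\mirrors_v$, unless $F\subseteq M$ and $\gamma\in J(M)$. So the following hold for all large $r$.
\begin{itemize}
\item[(a)] The sets $U_F$ have neighborhoods which embed in $\overline Y_v$, disjointly from each other and from the image of $C_v$.
\item[(b)] If $\gamma M$ meets the preimage of $U_F$ under the quotient by $J(F)$, where $\gamma\in J$ and $M\in\mirrors_v$, then $F\subseteq M$ and $\gamma\in J(M)$.
\end{itemize}

\smallskip
\textit{Step 2: a lattice for each $k$-dimensional flat.}
Let $F$ be a $k$-dimensional flat of $v$, and let $\sigma$ be the set of members of $\mirrors_v$ containing $F$. By Lemma~\ref{lem:sheets}, $F$ is a flat of $v^\tau$ for every $\tau\subseteq\sigma$, with the same set $\sigma$. We call $\{(v^\tau,F)\mid\tau\subseteq\sigma\}$ the \textit{class} of $(v,F)$. The group $G$ permutes the classes, with finitely many orbits and finite stabilizers. By (S3), the group $J_v(F)$ depends only on the class. So we can choose the sets $\widetilde E_F$ to depend only on the class, and to be $G$-equivariant. We take $r$ large enough for (a) and (b) to hold for all sheets.

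The group $\bigcap_{\tau\subseteq\sigma}\Gamma_{v^\tau}(F)$ acts cocompactly on $F$, and it contains $J_v(F)$ as a separable subgroup. By Scott's criterion \cite{Sco78}, it has a subgroup $\Delta_{v,F}\supseteq J_v(F)$ of finite index such that a neighborhood of $E_F$ embeds in the closed manifold $F/\Delta_{v,F}$. We may replace this subgroup by the intersection of its conjugates under the stabilizer of the class. Thus we can also arrange that $\Delta_{v,F}$ depends only on the class, $G$-equivariantly. Define
\[
J'_v=\langle J_v,\ \Delta_{v,F}\mid F \text{ a $k$-dimensional flat of } v\rangle<\Gamma_v .
\]
These groups satisfy (S1).

\smallskip
\textit{Step 3: the quotient by $J'_v$.}
Let $U'_F$ be the part of $(\overline{\hh^N}\setminus\partial F)/\Delta_{v,F}$ that projects to $(F/\Delta_{v,F})\setminus\inter E_F$. It is a closed disk bundle over a compact manifold, and over a neighborhood of $\partial E_F$ this bundle agrees with the one defining $U_F$. By (a), we can remove all the $U_F$ from $\overline Y_v$ and glue in the $U'_F$ instead. The result is compact, connected, and locally modelled on $\overline{\hh^N}$. So its interior $Y'_v$ is a complete convex cocompact hyperbolic manifold.

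Since $\widetilde E_F$ is convex, $(F/J_v(F))\setminus\inter E_F$ is a product $\partial E_F\times[0,\infty)$. Hence $Y_v$ deformation retracts to the part $Y^0_v$ that we have kept. Up to homotopy, $Y'_v$ is obtained from $Y^0_v$ by attaching each $F/\Delta_{v,F}$ along the connected subspace $E_F$. We identify the universal cover of $Y'_v$ with $\hh^N$, so that the covering map agrees with $\hh^N\to Y_v$ on the preimage of $Y_v^0$, which is connected. By van Kampen's theorem, the covering group is then $J'_v$.

\smallskip
\textit{Step 4: conditions \textup{(S2)} and \textup{(S3)}.}
Let $M\in\mirrors_v$. By (b), the hypersurface $\Sigma_{v,M}$ misses $U_F$ unless $F\subseteq M$. In that case it meets $U_F$ in the subbundle cut out by $M$. Since $\Delta_{v,F}$ fixes $F^\perp$, the mirror $M$ cuts out a co-oriented subbundle of $U'_F$ as well. Exchanging these subbundles gives a properly embedded, connected, two-sided totally geodesic hypersurface $\Sigma'_{v,M}\subset Y'_v$. This is the image of $M$.

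Consider a point which is standard for $J_v$ and projects to $Y^0_v$, or a point which projects to $U'_F$ under the quotient by $\Delta_{v,F}$. Its image in $Y'_v$ lies on $\Sigma'_{v,M}$ only if the point itself lies on $M$. Since $\Sigma'_{v,M}$ is embedded and two-sided, such a point is standard for $J'_v$. These points represent all of $Y'_v$, and they include $C_v$ by (a). This proves (S2).

Finally, van Kampen's theorem applies to $\Sigma'_{v,M}$ as it did to $Y'_v$, and gives
\[
J'_v(M)=\langle J_v(M),\ \Delta_{v,F}\mid F\subseteq M \text{ a $k$-dimensional flat of } v\rangle .
\]
The sheets $v$ and $v^M$ have the same flats in $M$, and the pairs $(v,F)$ and $(v^M,F)$ lie in the same class. So the right side is the same for $v$ and $v^M$, which proves (S3). The new system is $k$-closed because $J'_v(F)\supseteq\Delta_{v,F}$.
\end{proof}

\subsection{Gluing}\label{subsec:gluing}
Fix a system as in Proposition~\ref{prop:pieces}. By (S3), the identity of $M$ induces an isometry $\Sigma_{v,M}\to\Sigma_{v^M,M}$. The next lemma shows that it respects the intersections with the other hypersurfaces.

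\begin{lemma}\label{lem:standard}
If $M\in\mirrors_v$ and $p\in M$ is $v$-standard, then $p$ is $v^M$-standard.
\end{lemma}
\begin{proof}
Put $w=v^M$, and suppose that $p\in\gamma M'$, with $\gamma\in J_w$ and $M'\in\mirrors_w$. By Lemma~\ref{lem:clean}, $\gamma=\gamma_0\gamma_1$ with $\gamma_0\in J_w(M)=J_v(M)$ and $\gamma_1\in J_w(M')$. Then $M'$ meets $M$, so $M'\in\mirrors_v$. Since $p\in\gamma_0M'$ is $v$-standard, $\gamma_0$ fixes the normal of $M'$. Hence so does $\gamma$.
\end{proof}

Cut each $Y_v$ open along all the hypersurfaces $\Sigma_{v,M}$. This gives a compact hyperbolic manifold with convex polyhedral boundary, possibly disconnected. Glue each facet lying on one side of $\Sigma_{v,M}$ to the corresponding facet lying on the opposite side of $\Sigma_{v^M,M}$. Let $Y$ be the space obtained by doing this for all $v\in\sheets$ and $M\in\mirrors_v$.

\begin{lemma}\label{lem:manifold}
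The space $Y$ is a complete hyperbolic $N$-manifold, on which $G$ acts properly and cocompactly by isometries.
\end{lemma}
\begin{proof}
Represent a point of $Y_v$ by a $v$-standard point $p$, and let $\sigma$ be the set of members of $\mirrors_v$ through $p$. By Lemmas~\ref{lem:sheets} and \ref{lem:standard}, $p$ is $v^\tau$-standard for every $\tau\subseteq\sigma$, with the same set $\sigma$. So a small ball $B$ around $p$ embeds in each $Y_{v^\tau}$, and it is cut there into the same sectors, by the mirrors in $\sigma$. Write $(\tau,c)$ for the copy of the sector $c$ in $Y_{v^\tau}$.

If the sectors $c,c'$ are adjacent along $M$, then $(\tau,c)$ is glued to $(\tau\mathbin{\triangle}\{M\},c')$, where $\triangle$ denotes symmetric difference. Fix a sector $c_0$, and let $\sigma(c)$ be the set of mirrors separating $c$ from $c_0$. Then $\tau\mathbin{\triangle}\sigma(c)$ is unchanged by each gluing. So the sectors assemble into $2^{|\sigma|}$ disjoint copies of $B$, and $Y$ is a hyperbolic manifold.

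By (S1), each $g\in G$ induces isometries $Y_v\to Y_{gv}$, and these are compatible with the gluing. The action on $Y$ is proper and cocompact by \eqref{item:finite} in Lemma~\ref{lem:sheets}. In particular $Y$ is complete.
\end{proof}

\begin{theorem}\label{thm:lattice}
There are a uniform lattice $\Lambda<\isom(\hh^N)$ containing $G$, and a retraction $\Lambda\to G$ with torsion-free kernel.
\end{theorem}
\begin{proof}
We construct an equivariant local isometry $\iota:C\to Y$. If $p\in C$ lies on no mirror, then it is $v_p$-standard by (S2). So its image in $Y_{v_p}$ lies on none of the hypersurfaces, and it defines a point $\iota(p)\in Y$.

Now let $p\in C$ be arbitrary, and let $\sigma$ be the set of all mirrors through $p$. They cut a small ball $B$ around $p$ into sectors. Let $v$ be the sheet defined by the points of one sector $c_0$. Then $p\in C_v$, so $p$ is $v$-standard, and $\sigma\subseteq\mirrors_v$ by \eqref{item:through} in Lemma~\ref{lem:sheets}. The points of any other sector $c$ define the sheet $v^{\sigma(c)}$. Thus $\iota$ sends $c$ to $(\sigma(c),c)$, and these sectors form one of the copies of $B$ in the proof of Lemma~\ref{lem:manifold}. So $\iota$ extends to a local isometry on $C$, which is $G$-equivariant by construction.

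The component $Y_0$ of $Y$ containing $\iota(C)$ is $G$-invariant. Since $C$ is convex and $Y_0$ is complete, we can identify the universal cover of $Y_0$ with $\hh^N$ so that $\iota$ lifts to the inclusion $C\hookrightarrow\hh^N$. Each $g\in G$, viewed as an isometry of $\hh^N$, then lifts the isometry of $Y_0$ induced by $g$. The action on $Y_0$ is faithful: an element of its kernel would be a deck transformation of finite order, hence trivial.

Let $\Lambda$ be the group of all lifts of elements of $G$. It is a uniform lattice by Lemma~\ref{lem:manifold}, and $\Lambda=\pi_1(Y_0)\rtimes G$.
\end{proof}

\subsection{Virtual specialness}
As in \cite{LR24}, we deduce the specialness of $\Lambda$ from that of its arithmetic pieces. We need the following theorem from \cite{Wis21} (it is also a case of \cite[Theorem D]{GM23}): if a hyperbolic group splits as a finite graph of groups, with vertex and edge groups that are quasiconvex and virtually compact special, then it is virtually compact special.

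\begin{proposition}\label{prop:special}
The lattice $\Lambda$ is virtually compact special.
\end{proposition}
\begin{proof}
For $M\in\mirrors$, let $\Sigma_M\subset Y_0$ be the union of the facets that come from the hypersurfaces $\Sigma_{v,M}$, as $v$ varies. In a chart $B$ from Lemma~\ref{lem:manifold}, it is $B\cap M$ if $M\in\sigma$, and it is empty otherwise. So $\Sigma_M$ is an embedded totally geodesic hypersurface, co-oriented by a choice of side of $M$.

If $\Sigma_M$ meets $\Sigma_{M'}$, then $M$ and $M'$ belong to a common $\mirrors_v$. There are finitely many $G$-orbits of such pairs. By Theorem~\ref{thm:agol} and Lemma~\ref{lem:distinct}, there is a torsion-free subgroup $G''<G$ of finite index which does not identify the members of any such pair, and which does not exchange the two sides of any mirror. The $\Sigma_M$ then project to finitely many embedded, two-sided, totally geodesic hypersurfaces in the closed manifold $Y_0/G''$.

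Cut along these one after the other. At each stage we have compact hyperbolic manifolds with convex boundary, whose fundamental groups split as finite graphs of groups with quasiconvex vertex and edge groups. At the end we are left with components of the manifolds $Y_v$ cut open. Their fundamental groups are quasiconvex in the groups $\Gamma_v$, hence virtually compact special. Going back through the cuts, each edge group is quasiconvex in a vertex group that is already known to be virtually compact special. So the theorem quoted above applies at each stage, and $\pi_1(Y_0/G'')$ is virtually compact special. This group has finite index in $\Lambda$.
\end{proof}

\begin{thebibliography}{DLMR25}

\bibitem[Ago06]{Ago06} I.~Agol, \emph{Systoles of hyperbolic 4-manifolds}, arXiv:math/0612290.

\bibitem[Ago13]{Ago13} I.~Agol, \emph{The virtual Haken conjecture}, with an appendix by I.~Agol, D.~Groves and J.~Manning, Doc. Math. 18 (2013).

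\bibitem[BC08]{BC08} M.~Baker and D.~Cooper, \emph{A combination theorem for convex hyperbolic manifolds, with applications to surfaces in 3-manifolds}, J. Topol. 1 (2008).

\bibitem[BHW11]{BHW11} N.~Bergeron, F.~Haglund and D.~Wise, \emph{Hyperplane sections in arithmetic hyperbolic manifolds}, J. Lond. Math. Soc. 83 (2011).

\bibitem[BIM05]{BIM05} M.~Burger, A.~Iozzi and N.~Monod, \emph{Equivariant embeddings of trees into hyperbolic spaces}, Int. Math. Res. Not. (2005).

\bibitem[Bou97]{Bou97} M.~Bourdon, \emph{Sur la dimension de Hausdorff de l'ensemble limite d'une famille de sous-groupes convexes co-compacts}, C. R. Acad. Sci. Paris 325 (1997).

\bibitem[Bow93]{Bow93} B.~Bowditch, \emph{Geometrical finiteness for hyperbolic groups}, J. Funct. Anal. 113 (1993).

\bibitem[BR13]{BR13} O.~Baker and T.~Riley, \emph{Cannon--Thurston maps do not always exist}, Forum Math. Sigma 1 (2013).

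\bibitem[Bro16]{Bro16} S.~Brown, \emph{CAT($-1$) metrics on small cancellation groups}, preprint (2016).

\bibitem[BRR26]{BRR26} M.~Bustamante, E.~Reyes and S.~Riolo, \emph{Stably tangential strict hyperbolization}, arXiv:2604.05956.

\bibitem[BS00]{BS00} M.~Bonk and O.~Schramm, \emph{Embeddings of Gromov hyperbolic spaces}, Geom. Funct. Anal. 10 (2000).

\bibitem[BT11]{BT11} M.~Belolipetsky and S.~Thomson, \emph{Systoles of hyperbolic manifolds}, Algebr. Geom. Topol. 11 (2011).

\bibitem[BW12]{BW12} N.~Bergeron and D.~Wise, \emph{A boundary criterion for cubulation}, Amer. J. Math. 134 (2012).

\bibitem[CD95]{CD95} R.~Charney and M.~Davis, \emph{Strict hyperbolization}, Topology 34 (1995).

\bibitem[CDP90]{CDP90} M.~Coornaert, T.~Delzant and A.~Papadopoulos, \emph{G\'eom\'etrie et th\'eorie des groupes}, Lecture Notes in Math. 1441, Springer, 1990.

\bibitem[CT89]{CT89} J.~Carlson and D.~Toledo, \emph{Harmonic mappings of K\"ahler manifolds to locally symmetric spaces}, Publ. Math. IH\'ES 69 (1989).

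\bibitem[DFWZ23]{DFWZ23} S.~Douba, B.~Fl\'echelles, T.~Weisman and F.~Zhu, \emph{Cubulated hyperbolic groups admit Anosov representations}, arXiv:2309.03695.

\bibitem[DGK18]{DGK18} J.~Danciger, F.~Gu\'eritaud and F.~Kassel, \emph{Convex cocompactness in pseudo-Riemannian hyperbolic spaces}, Geom. Dedicata 192 (2018).

\bibitem[DLMR25]{DLMR25} S.~Douba, G.-S.~Lee, L.~Marquis and L.~Ruffoni, \emph{Convex cocompact groups in real hyperbolic spaces with limit set a Pontryagin sphere}, preprint (2025).

\bibitem[FT05]{FT05} A.~Felikson and P.~Tumarkin, \emph{A series of word-hyperbolic Coxeter groups}, preprint (2005).

\bibitem[Gir17]{Gir17} A.~Giralt, \emph{Cubulation of Gromov--Thurston manifolds}, Groups Geom. Dyn. 11 (2017).

\bibitem[Git99]{Git99} R.~Gitik, \emph{Ping-pong on negatively curved groups}, J. Algebra 217 (1999).

\bibitem[GM22]{GM22} D.~Groves and J.~Manning, \emph{Special IMM groups}, preprint (2022).

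\bibitem[GM23]{GM23} D.~Groves and J.~Manning, \emph{Hyperbolic groups acting improperly}, Geom. Topol. 27 (2023).

\bibitem[GMRS98]{GMRS98} R.~Gitik, M.~Mitra, E.~Rips and M.~Sageev, \emph{Widths of subgroups}, Trans. Amer. Math. Soc. 350 (1998).

\bibitem[Gro87]{Gro87} M.~Gromov, \emph{Hyperbolic groups}, in: Essays in group theory, Springer, 1987.

\bibitem[Gro93]{Gro93} M.~Gromov, \emph{Asymptotic invariants of infinite groups}, London Math. Soc. Lecture Note Ser. 182, 1993.

\bibitem[Haa79]{Haa79} U.~Haagerup, \emph{An example of a non nuclear $C^*$-algebra, which has the metric approximation property}, Invent. Math. 50 (1979).

\bibitem[HW08]{HW08} F.~Haglund and D.~Wise, \emph{Special cube complexes}, Geom. Funct. Anal. 17 (2008).

\bibitem[HW15]{HW15} M.~Hagen and D.~Wise, \emph{Cubulating hyperbolic free-by-cyclic groups: the general case}, Geom. Funct. Anal. 25 (2015).

\bibitem[IMM23]{IMM23} G.~Italiano, B.~Martelli and M.~Migliorini, \emph{Hyperbolic 5-manifolds that fiber over $S^1$}, Invent. Math. 231 (2023).

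\bibitem[Kap05]{Kap05} M.~Kapovich, \emph{Representations of polygons of finite groups}, Geom. Topol. 9 (2005).

\bibitem[Kap08]{Kap08} M.~Kapovich, \emph{Kleinian groups in higher dimensions}, in: Geometry and dynamics of groups and spaces, Progr. Math. 265, Birkh\"auser, 2008.

\bibitem[LR24]{LR24} J.-F.~Lafont and L.~Ruffoni, \emph{Special cubulation of strict hyperbolization}, Invent. Math. 236 (2024).

\bibitem[Mj17]{Mj17} M.~Mj, \emph{Cannon--Thurston maps for Kleinian groups}, Forum Math. Pi 5 (2017).

\bibitem[Mou88]{Mou88} G.~Moussong, \emph{Hyperbolic Coxeter groups}, Ph.D. thesis, The Ohio State University, 1988.

\bibitem[NR03]{NR03} G.~Niblo and L.~Reeves, \emph{Coxeter groups act on CAT(0) cube complexes}, J. Group Theory 6 (2003).

\bibitem[Ont20]{Ont20} P.~Ontaneda, \emph{Riemannian hyperbolization}, Publ. Math. IH\'ES 131 (2020).

\bibitem[OW11]{OW11} Y.~Ollivier and D.~Wise, \emph{Cubulating random groups at density less than $1/6$}, Trans. Amer. Math. Soc. 363 (2011).

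\bibitem[Rip82]{Rip82} E.~Rips, \emph{Subgroups of small cancellation groups}, Bull. London Math. Soc. 14 (1982).

\bibitem[Sag95]{Sag95} M.~Sageev, \emph{Ends of group pairs and non-positively curved cube complexes}, Proc. London Math. Soc. 71 (1995).

\bibitem[Sco78]{Sco78} P.~Scott, \emph{Subgroups of surface groups are almost geometric}, J. London Math. Soc. 17 (1978).

\bibitem[\'Swi20]{Swi20} J.~\'Swi\k{a}tkowski, \emph{Trees of manifolds as boundaries of spaces and groups}, Geom. Topol. 24 (2020).

\bibitem[Wis04]{Wis04} D.~Wise, \emph{Cubulating small cancellation groups}, Geom. Funct. Anal. 14 (2004).

\bibitem[Wis21]{Wis21} D.~Wise, \emph{The structure of groups with a quasiconvex hierarchy}, Ann. of Math. Stud. 209, Princeton Univ. Press, 2021.

\end{thebibliography}

\end{document}
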